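\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,microtype,lmodern}
\usepackage[authoryear]{natbib}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\bV}{\mathbf{V}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Ent}{Ent}

\title[An optimal Talagrand inequality for the complex Ginibre log-gas]{An optimal Talagrand inequality\\for the complex Ginibre log-gas}
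\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
  We prove that the complex Ginibre log-gas satisfies the quadratic transport
  inequality of Talagrand for symmetric probability measures, with the same
  optimal constant as its Gaussian reference measure, for every number of
  particles. We obtain in fact a stronger inequality for two measures, of
  Blaschke--Santaló type. The optimal Poincaré inequality of Chafaï and Suzuki
  follows by linearization, and optimal Gaussian concentration for symmetric
  Lipschitz observables follows by duality. The result holds at every inverse
  temperature $\beta\in[0,2]$, and extends to rotationally invariant strongly
  subharmonic potentials. The proof applies the Hörmander estimate to many
  copies of the gas, tilted by a squared Wasserstein distance between
  empirical measures. We also obtain a dimension-free log-Sobolev inequality
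  for the gas perturbed by a microscopic Gaussian noise, and optimal transport
  and log-Sobolev inequalities for the Coulomb energy relative to the circular
  law.
\end{abstract}
\maketitle
{\footnotesize\tableofcontents}

\section{Introduction and main result}

Let $n\geq1$ and $\beta\geq0$. We study the planar log-gas, or Coulomb gas,
\begin{equation}\label{eq:mu}
  \dd\mu_{n,\beta}=\frac{1}{c_{n,\beta}}\ee^{-n|z|^2}|V_n(z)|^\beta\,\dd z,
  \qquad
  V_n(z)=\prod_{1\leq j<k\leq n}(z_k-z_j),
\end{equation}
a probability measure on $\CC^n\equiv\RR^{2n}$. Here $|z|$ is the Euclidean
norm and $\dd z$ is the Lebesgue measure. The complex Ginibre log-gas is
$\mu_n=\mu_{n,2}$. It is the law of the eigenvalues of a matrix with
independent centered complex Gaussian entries of variance $1/n$, see
\cite{Ginibre}, and
\begin{equation}\label{eq:cn}
  c_{n,2}=\pi^nn^{-n(n+1)/2}\prod_{k=1}^nk!.
\end{equation}
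We write $\gamma_n=\mu_{n,0}$ for the Gaussian case.

Although $\mu_n$ is far from log-concave when $n\geq2$,
\citet[Th.~1.1]{Chafai} and, independently, \cite{Suzuki} proved the optimal
Poincaré inequality
\begin{equation}\label{eq:pi}
  \Var_{\mu_n}(f)\leq\frac{1}{2n}\int|\nabla f|^2\,\dd\mu_n
\end{equation}
for real-valued symmetric $f$. This inequality describes infinitesimal
perturbations of $\mu_n$, and it gives only exponential tails for Lipschitz
observables. We show that it is the linearization of an inequality which holds
for arbitrary symmetric perturbations, with no loss in the constant.

\subsection{Main result}

A function or a measure on $\CC^n$ is \emph{symmetric} when it is invariant
under the group $\mathfrak{S}_n$ of permutations of the coordinates. The
relative entropy and the quadratic Wasserstein distance are
\[
  H(\nu\mid\mu)=\int\log\frac{\dd\nu}{\dd\mu}\,\dd\nu
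  \quad\text{and}\quad
  W_2(\nu,\nu')^2=\inf_{X\sim\nu,\ X'\sim\nu'}\EE|X-X'|^2,
\]
with $H(\nu\mid\mu)=+\infty$ when $\nu$ is not absolutely continuous with
respect to $\mu$. We denote by $R_\theta\nu$ the image of $\nu$ by
$z\mapsto\ee^{\ii\theta}z$, which rotates all the particles by the same angle.

\begin{theorem}[Optimal Talagrand inequality]\label{th:main}
  For all $n\geq1$, all $\beta\in[0,2]$, and every symmetric probability
  measure $\nu$ on $\CC^n$,
  \begin{equation}\label{eq:T2}
    nW_2(\nu,\mu_{n,\beta})^2\leq H(\nu\mid\mu_{n,\beta}).
  \end{equation}
  More generally, for all symmetric probability measures $\nu_0$ and $\nu_1$
  on $\CC^n$,
  \begin{equation}\label{eq:T2sym}
    n\inf_{\theta\in\RR}W_2(\nu_0,R_\theta\nu_1)^2
    \leq H(\nu_0\mid\mu_{n,\beta})+H(\nu_1\mid\mu_{n,\beta}).
  \end{equation}
  If $Z\sim\mu_{n,\beta}$, then equality holds in \eqref{eq:T2} for the law of
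  $Z+(a,\ldots,a)$, $a\in\CC$, and in \eqref{eq:T2sym} for the laws of
  $\lambda Z$ and $Z/\lambda$, $\lambda>0$.
\end{theorem}

Theorem \ref{th:main} is proved in Section \ref{se:proof:main}. Since
$\mu_{n,\beta}$ is rotationally invariant, \eqref{eq:T2} is the case
$\nu_1=\mu_{n,\beta}$ of \eqref{eq:T2sym}. No rotational invariance is
required of $\nu$, $\nu_0$, or $\nu_1$.

\begin{corollary}[Gaussian concentration and Poincaré inequality]\label{co:conc}
  Let $n\geq1$, $\beta\in[0,2]$, and $\mu=\mu_{n,\beta}$. Let $f\in L^1(\mu)$
  be real-valued and symmetric, and set $\widetilde f=f-\int f\,\dd\mu$.
  \begin{enumerate}
  \item If $f$ is $L$-Lipschitz, $L>0$, then for all $r\geq0$,
    \[
      \log\int\ee^{\widetilde f}\,\dd\mu\leq\frac{L^2}{4n}
      \quad\text{and}\quad
      \mu(\widetilde f\geq r)\leq\ee^{-nr^2/L^2}.
    \]
  \item If $f$ is $\mathcal{C}^1$ and $f-K|\cdot|^2$ is concave for some
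    $0\leq K<n$, then
    \[
      \log\int\ee^{\widetilde f}\,\dd\mu
      \leq\frac{1}{4(n-K)}\int|\nabla f|^2\,\dd\mu.
    \]
  \item If $f\in\mathcal{C}^\infty_c(\CC^n,\RR)$, then
    $\Var_\mu(f)\leq\frac{1}{2n}\int|\nabla f|^2\,\dd\mu$.
  \end{enumerate}
\end{corollary}

The proof is in Section \ref{se:proof:co}. The third property extends to the
Sobolev closure by density, and for $\beta=2$ it is \eqref{eq:pi}.

The closest earlier work, besides \cite{Chafai} and \cite{Suzuki}, is
\cite{BoursierLeble}. For $\beta\leq2$, these authors obtain a Poincaré
inequality and an exponential concentration estimate for a wide family of
observables of the one-component plasma, uniformly in the number of particles.
They factor $|V_n|^2$ out of the Gibbs weight and apply the Hörmander estimate
to what remains. We reach $\beta<2$ by the same device, and we do not claim
this range of temperatures as new at the level of the Poincaré inequality. In
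the much hotter regime where $\beta$ is of order $1/n$, uniform log-Sobolev
inequalities are proved by \cite{Rosenzweig}, see also \cite{GLNW} for the
torus. They imply transport inequalities in that regime by \cite{OttoVillani}.
To our knowledge, at fixed $\beta>0$, the inequality \eqref{eq:T2} was not
known even up to a factor independent of $n$.

Our proof combines two known ideas. The first is that the $\bar\partial$
estimate of \cite{Hormander} becomes a variance inequality when the weight and
the test function are both invariant under rotations, see \cite{Berndtsson}
and \cite{Cordero05}, and \cite{BKM} for a recent use in particle systems. The
second, due to \cite{Gozlan}, is that a Talagrand inequality can be read from
the deviations of the empirical measure of many independent copies. What makes
them work together is the following observation. The squared distance between
two empirical measures, taken modulo rotations, is rotationally invariant, and
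after conjugating one of the two samples its complex Hessian is at most the
identity. We can therefore tilt the copies of the gas by this function and
keep the variance inequality, all the way up to the optimal constant.

\subsection{Gaussian and real cases}

For the Gaussian measure, \eqref{eq:T2} is due to \cite{Talagrand}. A sharp
Gaussian inequality for two measures, one of them centered, is due to
\cite{Fathi}, who showed that it is equivalent to the functional
Blaschke--Santaló inequality. In \eqref{eq:T2sym} the infimum over rotations
takes the place of centering. It cannot be dropped, as the translations by $a$
and $-a$ show. The inequality \eqref{eq:T2sym} is also a relative of the
Santaló inequality for circled convex bodies that \cite{Cordero02} derived by
complex interpolation.

For log-gases on the real line with quadratic confinement, the energy is
strongly convex once the particles are ordered. Optimal inequalities then
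follow from convexity, see \cite{ChafaiLehec}. No such reduction is available
in the plane.

\subsection{Nonsymmetric case and low temperatures}\label{ss:necessity}

The symmetry of $\nu$ is needed in \eqref{eq:T2}. Without it, the
linearization would give \eqref{eq:pi} for $f(z)=\Re z_1$. As noted in
\cite{Chafai}, this function has variance $(n+1)/(4n)$ under $\mu_n$, which
violates \eqref{eq:pi} for $n\geq2$.

Some restriction on $\beta$ is needed too. Let $n=2$ and write
$(z_1-z_2)/\sqrt2=r\ee^{\ii\alpha}$. Under $\mu_{2,\beta}$, the angle $\alpha$
is uniform and independent of $r$, and $\EE r^2=(\beta+2)/4$. The function
$f=r\cos(2\alpha)$ is symmetric and Lipschitz, with variance $(\beta+2)/8$ and
$\EE|\nabla f|^2=5/2$. Hence Corollary \ref{co:conc}(3), and with it
\eqref{eq:T2}, fails when $n=2$ and $\beta>3$.

\subsection{Linear statistics}

Let $Z\sim\mu_{n,\beta}$ with $\beta\in[0,2]$, and let $g:\CC\to\RR$ be
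$1$-Lipschitz. The function $z\mapsto\sum_jg(z_j)$ is $\sqrt n$-Lipschitz, so
Corollary \ref{co:conc} gives, for all $n\geq1$ and $t\in\RR$,
\begin{equation}\label{eq:linear}
  \EE\exp\Bigl(t\sum_{j=1}^n\bigl(g(Z_j)-\EE g(Z_j)\bigr)\Bigr)\leq\ee^{t^2/4}.
\end{equation}
This is an equality for $g=\Re$, since $Z_1+\cdots+Z_n$ is a standard complex
Gaussian variable.

Nonlinear statistics are covered as well. Let
$\eta_z=\frac1n\sum_j\delta_{z_j}$, and let $\mu_\circ$ be the circular law,
that is, the uniform law on the unit disc. Since
$z\mapsto W_2(\eta_z,\mu_\circ)$ is $n^{-1/2}$-Lipschitz,
\begin{equation}\label{eq:W2conc}
  \mathbb{P}\bigl(|W_2(\eta_Z,\mu_\circ)-\EE W_2(\eta_Z,\mu_\circ)|\geq r\bigr)
  \leq2\ee^{-n^2r^2},\qquad r\geq0.
\end{equation}
Sub-Gaussian bounds are proved by \cite{CHM} for the distance $W_1$, and by
\cite{Berman} for linear statistics in terms of the Dirichlet norm of $g$.
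Their results allow more general potentials and are centered at the
equilibrium measure. For the Ginibre gas they carry error terms of order
$n\log n$ or $n$ in the exponent. The bounds \eqref{eq:linear} and
\eqref{eq:W2conc} are centered at the mean and have no error term.

\subsection{Log-Sobolev inequalities}

Set $\Ent_\mu(u)=\int u\log u\,\dd\mu-\int u\,\dd\mu\,\log\int u\,\dd\mu$.
\citet[Problem~1.11]{Chafai} asks whether $\mu_n$ satisfies a dimension-free
log-Sobolev inequality for symmetric functions, and proves one for functions
of the moduli. We do not settle this problem. Theorem \ref{th:main} gives two
partial answers, neither of which is restricted to radial functions.

\begin{corollary}[Dimension-free log-Sobolev inequalities]\label{co:lsi}
  Let $n\geq1$, $\beta\in[0,2]$, and $\mu=\mu_{n,\beta}$.
  \begin{enumerate}
  \item Let $u>0$ be symmetric and $\mathcal{C}^1$, with $u\log u\in L^1(\mu)$.
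    If $\log u+K|\cdot|^2$ is convex for some $0\leq K<n$, then
    \[
      \Ent_\mu(u)\leq\frac{n}{(n-K)^2}\int\frac{|\nabla u|^2}{u}\,\dd\mu.
    \]
  \item Let $t>1$, and let $\mu^t$ be the law of $Z+\sqrt t\,\xi$, where
    $Z\sim\mu$ and $\xi\sim\gamma_n$ are independent. Then for every symmetric
    $f\in\mathcal{C}^\infty_c(\CC^n,\RR)$,
    \[
      \Ent_{\mu^t}(f^2)
      \leq\Bigl(t+\frac{4t^2}{(t-1)^2}\Bigr)\frac1n\int|\nabla f|^2\,\dd\mu^t.
    \]
  \end{enumerate}
\end{corollary}

The proof is in Section \ref{se:proof:co}. In the second property each
particle moves by a distance of order $n^{-1/2}$, which is the typical spacing
in the Ginibre gas.

\subsection{Circular law}

At the level of the large deviation rate function, we obtain the optimal
log-Sobolev inequality as well. Let $\mathcal{P}_2(\CC)$ be the set of
probability measures on $\CC$ with a finite second moment. For
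$\eta\in\mathcal{P}_2(\CC)$, set
\[
  \cI(\eta)=\iint\log\frac1{|z-w|}\,\dd\eta(z)\dd\eta(w)\in(-\infty,+\infty]
  \quad\text{and}\quad
  \cF(\eta)=\int|z|^2\,\dd\eta+\cI(\eta)-\frac34.
\]
The constant is chosen so that $\cF(\mu_\circ)=0$. For $\tau>0$, the
Moreau--Yosida envelope of $\cF$ is
\[
  \cF_\tau(\eta)=\inf_{\sigma\in\mathcal{P}_2(\CC)}
  \Bigl\{\cF(\sigma)+\frac1\tau W_2(\eta,\sigma)^2\Bigr\}.
\]

\begin{theorem}[Optimal Coulomb transport and log-Sobolev inequalities]\label{th:circ}
  For all $\eta\in\mathcal{P}_2(\CC)$ and $\tau>0$,
  \begin{align}
    W_2(\eta,\mu_\circ)^2&\leq\cF(\eta),\label{eq:circ:T2}\\
    (1+\tau)\cF_\tau(\eta)&\leq\cF(\eta).\label{eq:circ:MY}
  \end{align}
  If moreover $\eta$ has a bounded density, then
  \begin{equation}\label{eq:circ:LSI}
    \cF(\eta)\leq\int\Bigl|z-\int\frac{z-w}{|z-w|^2}\,\dd\eta(w)\Bigr|^2\dd\eta(z).
  \end{equation}
  The translates of $\mu_\circ$ give equality in all three inequalities.
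\end{theorem}

Theorem \ref{th:circ} is proved in Section \ref{se:proof:circ}. It requires no
lower bound on the density, and the constant does not depend on its upper
bound.

\cite{CHM} proved that $W_1(\eta,\mu_\circ)^2\leq C\cF(\eta)$, as part of a
result for general potentials and dimensions. They asked for a $W_2$ version,
and raised the question of Coulomb log-Sobolev inequalities. Theorem
\ref{th:circ} answers both for the quadratic potential in the plane. Its
counterparts on the real line are the free Talagrand and log-Sobolev
inequalities, see \cite{BianeVoiculescu}, \cite{Biane}, and \cite{HPU}. As in
the last two works, we pass to the limit in a finite gas.

\subsection{Non-quadratic potential}

\begin{theorem}[Strongly subharmonic potentials]\label{th:nonquad}
  Let $n\geq1$, $\beta\in[0,2]$, and $\rho>0$. Let $Q:\CC\to\RR$ be continuous
  and rotationally invariant, with $Q-\frac\rho2|\cdot|^2$ subharmonic. Let
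  $\mu$ be the probability measure on $\CC^n$ with density proportional to
  $\ee^{-n\sum_jQ(z_j)}|V_n(z)|^\beta$. Then for all symmetric probability
  measures $\nu_0$ and $\nu_1$ on $\CC^n$,
  \[
    \frac{n\rho}{2}\inf_{\theta\in\RR}W_2(\nu_0,R_\theta\nu_1)^2
    \leq H(\nu_0\mid\mu)+H(\nu_1\mid\mu).
  \]
  In particular, $\frac{n\rho}{2}W_2(\nu,\mu)^2\leq H(\nu\mid\mu)$ for every
  symmetric probability measure $\nu$.
\end{theorem}

For $\beta=2$, its linearization is the Poincaré inequality of
\citet[Th.~1.14]{Chafai}.

\begin{remark}[No log-Sobolev inequality in this generality]\label{rm:nolsi}
  Under these assumptions, the log-Sobolev constant is not bounded in terms of
  $n$ and $\rho$. Take $n=1$, $\rho=2$, and
  $Q(z)=|z|^2+2\log(1+|z|^2/\varepsilon^2)$, and fix a nonzero smooth $f$
  supported in $\{1\leq|z|\leq2\}$. As $\varepsilon\to0$, the density of $\mu$
  on this annulus is of order $\varepsilon^2$. Thus
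  $\int|\nabla f|^2\,\dd\mu$ is of order $\varepsilon^2$, while
  $\Ent_\mu(f^2)$ is of order $\varepsilon^2\log(1/\varepsilon)$. In
  particular, Theorem \ref{th:nonquad} cannot be deduced from the
  Otto--Villani theorem.
\end{remark}

\subsection{Open problems}

\begin{problem}[Removing the noise]
  Does $\mu_n$ itself satisfy the log-Sobolev inequality for symmetric
  functions with the Gaussian constant, as asked in \cite{Chafai}? The
  inequality \eqref{eq:circ:LSI} suggests that it does. By Remark
  \ref{rm:nolsi}, a proof must use more than a lower bound on the complex
  Hessian and rotational invariance.
\end{problem}

\begin{problem}[Range of temperatures]
  Does \eqref{eq:T2} hold for all $n$ for some $\beta\in(2,3]$?
\end{problem}

\section{Proof of Theorems \ref{th:main} and \ref{th:nonquad}}
\label{se:proof:main}

We work with the measure $\mu$ of Theorem \ref{th:nonquad} and set
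$\kappa=n\rho/2$. The case $Q=|\cdot|^2$, $\rho=2$, $\kappa=n$ is that of
Theorem \ref{th:main}. We first prove a variance inequality for several
interacting copies of the gas, and integrate it into an entropy inequality. We
then apply the latter to a distance between empirical measures, and let the
number of copies tend to infinity.

For $m\geq1$, we write $z=(z^1,\ldots,z^m)\in(\CC^n)^m=\CC^{nm}$ and
\[
  \bV(z)=V_n(z^1)\cdots V_n(z^m).
\]
This polynomial is homogeneous of degree $d=mn(n-1)/2$. The group
$\Gamma=\mathfrak{S}_n^m$ permutes the coordinates within each block, and
$\bV(\sigma z)=\operatorname{sgn}(\sigma)\bV(z)$, where
$\operatorname{sgn}(\sigma)$ is the product of the $m$ signatures. We call a
function $F$ on $\CC^{nm}$ \emph{invariant} when
\[
  F(\ee^{\ii\theta}\sigma z)=F(z)
  \quad\text{for all }\theta\in\RR,\ \sigma\in\Gamma,\ z\in\CC^{nm}.
\]
The permutation may vary from block to block, but the angle is common to all
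blocks.

We use two elementary consequences of the sub-mean value inequality. First, an
invariant plurisubharmonic function $\psi$ satisfies
\begin{equation}\label{eq:min0}
  \psi(0)\leq\frac1{2\pi}\int_0^{2\pi}\psi(\ee^{\ii\theta}z)\,\dd\theta=\psi(z).
\end{equation}
In particular $Q\geq Q(0)+\frac\rho2|\cdot|^2$, so that $\mu$ is well defined
and has Gaussian tails. Second, if each function of a family satisfies the
sub-mean value inequality on complex lines, then so does their supremum. This
supremum is therefore plurisubharmonic as soon as it is continuous.

\subsection{Hörmander estimate and invariant functions}

This step is the only one that uses the assumption $\beta\leq2$. We write
$\bar\partial_{z_k}=\frac12(\partial_{x_k}+\ii\partial_{y_k})$, and
$|\alpha|^2=\sum_k|\alpha_k|^2$ for a $(0,1)$-form
$\alpha=\sum_k\alpha_k\dd\bar z_k$. The following statement is a special case
of \citet[Th.~2.2.1$'$]{Hormander}. Its reduction to smooth weights is
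recalled in Appendix \ref{se:app}.

\begin{lemma}[Hörmander estimate]\label{le:hormander}
  Let $a>0$, and let $w\not\equiv-\infty$ be a function on $\CC^\ell$ such
  that $w-a|\cdot|^2$ is plurisubharmonic. Let $\alpha$ be a
  $\bar\partial$-closed $(0,1)$-form with $L^2_{\mathrm{loc}}$ coefficients
  and $\int|\alpha|^2\ee^{-w}\dd z<\infty$. Then there exists
  $u\in L^2_{\mathrm{loc}}$ such that $\bar\partial u=\alpha$ in the sense of
  distributions and
  \[
    \int|u|^2\ee^{-w}\,\dd z\leq\frac1a\int|\alpha|^2\ee^{-w}\,\dd z.
  \]
\end{lemma}

\begin{lemma}[Variance of invariant functions]\label{le:var}
  Let $a>0$, and let $\Phi:\CC^{nm}\to\RR$ be continuous and invariant, with
  $\Phi-a|\cdot|^2$ plurisubharmonic. Let $\pi$ be the probability measure
  with density proportional to $|\bV|^\beta\ee^{-\Phi}$. Then for every
  real-valued, invariant, and locally Lipschitz $F\in L^2(\pi)$,
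  \[
    \Var_\pi(F)\leq\frac1{4a}\int|\nabla F|^2\,\dd\pi.
  \]
\end{lemma}

\begin{proof}
  By \eqref{eq:min0} we have $\Phi\geq\Phi(0)+a|\cdot|^2$, so $\pi$ is well
  defined. We may assume that the right-hand side is finite. Set
  \[
    w=\Phi+(2-\beta)\log|\bV|,
  \]
  with $w=\Phi$ when $\beta=2$. The function $w$ is invariant, and
  $|\bV|^2\ee^{-w}=|\bV|^\beta\ee^{-\Phi}$ almost everywhere. Since $\bV$ is
  holomorphic and $\beta\leq2$, the function $w-a|\cdot|^2$ is
  plurisubharmonic.

  The form $\alpha=\bar\partial(\bV F)=\bV\bar\partial F$ is
  $\bar\partial$-closed, and $|\alpha|^2=\frac14|\bV|^2|\nabla F|^2$ because
  $F$ is real. Lemma \ref{le:hormander} provides $u$ with
  $\bar\partial u=\alpha$ and
  \begin{equation}\label{eq:u}
    \int|u|^2\ee^{-w}\,\dd z
    \leq\frac1{4a}\int|\nabla F|^2|\bV|^\beta\ee^{-\Phi}\,\dd z.
  \end{equation}
  The function $h=\bV F-u$ belongs to $L^2(\ee^{-w})$ and satisfies
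  $\bar\partial h=0$, so it has an entire representative. Consider the
  operator
  \[
    Pv(z)=\frac1{|\Gamma|}\sum_{\sigma\in\Gamma}\frac{\operatorname{sgn}(\sigma)}{2\pi}
    \int_0^{2\pi}\ee^{-\ii d\theta}v(\ee^{\ii\theta}\sigma z)\,\dd\theta.
  \]
  It is an average of isometries of $L^2(\ee^{-w})$, hence a contraction. The
  invariance of $F$ gives $P(\bV F)=\bV F$.

  The integral over $\theta$ extracts from the Taylor series of $h$ its
  homogeneous part of degree $d$. Thus $Ph$ is a homogeneous holomorphic
  polynomial of degree $d$, possibly zero, which is antisymmetric in each
  block. It is divisible by each of the pairwise non-proportional linear forms
  $z^i_k-z^i_j$, $j<k$, hence by their product $\bV$. Since $\bV$ has degree
  $d$, we get $Ph=\lambda\bV$ for some $\lambda\in\CC$. Therefore
  $\bV(F-\lambda)=Pu$, and
  \[
    \int|F-\lambda|^2|\bV|^\beta\ee^{-\Phi}\,\dd z
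    =\int|Pu|^2\ee^{-w}\,\dd z\leq\int|u|^2\ee^{-w}\,\dd z.
  \]
  We conclude with \eqref{eq:u} and
  $\Var_\pi(F)\leq\int|F-\lambda|^2\,\dd\pi$.
\end{proof}

\subsection{Exponential tilting}

This step applies Lemma \ref{le:var} along a family of tilted measures. The
constants obtained do not depend on the number $m$ of copies.

\begin{lemma}[Entropy inequality]\label{le:tilt}
  Let $b,c>0$, and let $G:\CC^{nm}\to[0,\infty)$ be invariant. Assume that
  $b|\cdot|^2-G$ is plurisubharmonic and that $\sqrt G$ is
  $\sqrt c$-Lipschitz. Then for all $0<s<\kappa/b$ and every probability
  measure $\nu$ on $\CC^{nm}$,
  \[
    \int G\,\dd\nu\leq\frac1sH(\nu\mid\mu^{\otimes m})
    +\Bigl(1-\frac{sb}{\kappa}\Bigr)^{-c/b}\int G\,\dd\mu^{\otimes m}.
  \]
\end{lemma}

\begin{proof}
  For $0\leq s<\kappa/b$, the function
  $\Phi_s(z)=n\sum_{i,j}Q(z^i_j)-sG(z)$ is continuous and invariant, and
  \[
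    \Phi_s(z)-(\kappa-sb)|z|^2
    =\sum_{i,j}\bigl(nQ(z^i_j)-\kappa|z^i_j|^2\bigr)+s\bigl(b|z|^2-G(z)\bigr)
  \]
  is plurisubharmonic. By \eqref{eq:min0}, the convex function
  $\Lambda(s)=\log\int\ee^{sG}\dd\mu^{\otimes m}$ is finite for $s<\kappa/b$,
  and hence smooth there. Let $\pi_s=\ee^{sG-\Lambda(s)}\mu^{\otimes m}$, whose
  density is proportional to $|\bV|^\beta\ee^{-\Phi_s}$. The function $G$ is
  locally Lipschitz, with $|\nabla G|^2\leq4cG$ almost everywhere. Lemma
  \ref{le:var} with $F=G$ and $a=\kappa-sb$ gives
  \[
    \Lambda''(s)=\Var_{\pi_s}(G)\leq\frac{c}{\kappa-sb}\int G\,\dd\pi_s
    =\frac{c}{\kappa-sb}\Lambda'(s).
  \]
  By the Grönwall lemma, $\Lambda'(s)\leq(1-sb/\kappa)^{-c/b}\Lambda'(0)$,
  where $\Lambda'(0)=\int G\,\dd\mu^{\otimes m}$. Since $\Lambda$ is convex
  and $\Lambda(0)=0$, we have $\Lambda(s)\leq s\Lambda'(s)$. It remains to use
  the Gibbs variational inequality
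  $s\int G\,\dd\nu\leq H(\nu\mid\mu^{\otimes m})+\Lambda(s)$.
\end{proof}

\subsection{Wasserstein distance modulo rotations}

This step constructs the function $G$. For probability measures on $\CC^n$
with finite second moments, set
\[
  D(\nu,\nu')=\inf_{\theta\in\RR}W_2(\nu,R_\theta\nu').
\]
The maps $R_\theta$ form a group of isometries for $W_2$. Thus $D$ is a
pseudometric, $D\leq W_2$, and $D$ is unchanged when either argument is
rotated. For $N\geq1$ and $x=(x^1,\ldots,x^N)\in(\CC^n)^N$, define the
symmetrized empirical measure
\[
  L_x=\frac1{N\,n!}\sum_{i=1}^N\sum_{\sigma\in\mathfrak{S}_n}\delta_{\sigma x^i}.
\]
It is a probability measure on $\CC^n$, each atom being a whole configuration
of the gas. We take $m=2N$, and we set, for $x,y\in(\CC^n)^N$,
\begin{equation}\label{eq:G}
  G_N(x,y)=N\,D(L_x,L_{\bar y})^2,
\end{equation}
where $\bar y$ is the coordinatewise complex conjugate of $y$.

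\begin{lemma}[Complex Hessian of the distance]\label{le:G}
  The function $G_N$ satisfies the assumptions of Lemma \ref{le:tilt} with
  $b=1$ and $c=2$.
\end{lemma}

\begin{proof}
  Permutations within blocks do not change $L_x$ or $L_{\bar y}$. Multiplying
  $(x,y)$ by $\ee^{\ii\theta}$ replaces them by $R_\theta L_x$ and
  $R_{-\theta}L_{\bar y}$, which does not change $D$. Hence $G_N$ is
  invariant.

  Coupling $\sigma x^i$ with $\sigma x'^i$ gives
  $NW_2(L_x,L_{x'})^2\leq|x-x'|^2$. By the triangle inequality,
  \[
    \bigl|\sqrt{G_N(x,y)}-\sqrt{G_N(x',y')}\bigr|
    \leq|x-x'|+|y-y'|\leq\sqrt2\,|(x,y)-(x',y')|.
  \]

  Finally, let $J=\{1,\ldots,N\}\times\mathfrak{S}_n$, and write
  $x^{(k)}=\sigma x^i$ for $k=(i,\sigma)\in J$. Let $\mathcal{B}$ be the set
  of nonnegative matrices $(p_{kl})_{k,l\in J}$ whose rows and columns all sum
  to $1/|J|$. This set does not depend on $(x,y)$, and
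  \[
    W_2(L_x,R_\theta L_{\bar y})^2
    =\min_{p\in\mathcal{B}}\sum_{k,l\in J}p_{kl}
    \bigl|x^{(k)}-\ee^{\ii\theta}\overline{y^{(l)}}\bigr|^2.
  \]
  Expanding the squares, we obtain
  \[
    |x|^2+|y|^2-G_N(x,y)
    =2N\sup_{\theta\in\RR,\ p\in\mathcal{B}}
    \Re\Bigl(\ee^{-\ii\theta}\sum_{k,l\in J}p_{kl}\sum_{j=1}^nx^{(k)}_jy^{(l)}_j\Bigr).
  \]
  Thanks to the conjugation in \eqref{eq:G}, the right-hand side is a supremum
  of real parts of holomorphic polynomials in $(x,y)$. It is continuous, hence
  plurisubharmonic.
\end{proof}

\subsection{Proof of the transport inequality}

Let $\nu_0$ and $\nu_1$ be symmetric. We may assume that both have finite
entropy relative to $\mu$. Since $\mu$ has Gaussian tails, the Gibbs
variational inequality shows that they have finite second moments.

Let $X\sim\nu_0^{\otimes N}$ and $Y\sim\nu_1^{\otimes N}$ be independent. Take
a coupling of $\frac1N\sum_i\delta_{X^i}$ and $\nu_0$, and average it over the
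simultaneous action of $\mathfrak{S}_n$ on its two variables. Since $\nu_0$ is
symmetric, the result is a coupling of $L_X$ and $\nu_0$ with the same cost.
Lemma \ref{le:emp}(1) then gives $\EE W_2(L_X,\nu_0)^2\to0$ as $N\to\infty$,
and likewise $\EE W_2(L_Y,\nu_1)^2\to0$. From
\[
  |D(L_X,L_Y)-D(\nu_0,\nu_1)|\leq W_2(L_X,\nu_0)+W_2(L_Y,\nu_1)
\]
we deduce that
\begin{equation}\label{eq:lln}
  \lim_{N\to\infty}\frac1N\EE\,G_N(X,\bar Y)=D(\nu_0,\nu_1)^2.
\end{equation}
The measure $\mu$ is invariant under conjugation. This has two consequences.
First, the law of $(X,\bar Y)$ has entropy
$N(H(\nu_0\mid\mu)+H(\nu_1\mid\mu))$ relative to $\mu^{\otimes2N}$. Second,
\eqref{eq:lln} with $\nu_0=\nu_1=\mu$ reads
\begin{equation}\label{eq:lln0}
  \lim_{N\to\infty}\frac1N\int G_N\,\dd\mu^{\otimes2N}=0.
\end{equation}
Fix $0<s<\kappa$. By Lemmas \ref{le:tilt} and \ref{le:G},
\[
  \frac1N\EE\,G_N(X,\bar Y)
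  \leq\frac{H(\nu_0\mid\mu)+H(\nu_1\mid\mu)}{s}
  +\Bigl(1-\frac s\kappa\Bigr)^{-2}\frac1N\int G_N\,\dd\mu^{\otimes2N}.
\]
We let $N\to\infty$, using \eqref{eq:lln} and \eqref{eq:lln0}, and then
$s\uparrow\kappa$. This gives
\[
  \kappa D(\nu_0,\nu_1)^2\leq H(\nu_0\mid\mu)+H(\nu_1\mid\mu).
\]
Since $R_\theta\mu=\mu$, we have $D(\nu,\mu)=W_2(\nu,\mu)$. This proves
Theorem \ref{th:nonquad}, as well as \eqref{eq:T2} and \eqref{eq:T2sym}.

\subsection{Proof of sharpness}

Let $\mu=\mu_{n,\beta}$ and $Z\sim\mu$, so that $\EE Z=0$. Let $\nu$ be the
law of $Z+(a,\ldots,a)$. This translation leaves $V_n$ unchanged, hence
\[
  \log\frac{\dd\nu}{\dd\mu}(z)=2n\Re\Bigl(\bar a\sum_{j=1}^nz_j\Bigr)-n^2|a|^2
  \quad\text{and}\quad H(\nu\mid\mu)=n^2|a|^2.
\]
Comparing the means gives $W_2(\nu,\mu)^2\geq n|a|^2$, so \eqref{eq:T2} is an
equality.

Next, let $\nu^\lambda$ be the law of $\lambda Z$, and set
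$q=n+\beta n(n-1)/4$. The homogeneity of $V_n$ gives $n\EE|Z|^2=q$ and
\[
  \log\frac{\dd\nu^\lambda}{\dd\mu}(z)=n(1-\lambda^{-2})|z|^2-2q\log\lambda,
  \quad\text{hence}\quad
  H(\nu^\lambda\mid\mu)=q(\lambda^2-1-2\log\lambda).
\]
Thus $H(\nu^\lambda\mid\mu)+H(\nu^{1/\lambda}\mid\mu)=q(\lambda-1/\lambda)^2$.
The triangle inequality through $\delta_0$ gives
$D(\nu^\lambda,\nu^{1/\lambda})\geq|\lambda-1/\lambda|\sqrt{q/n}$, so
\eqref{eq:T2sym} is an equality. This completes the proof of Theorem
\ref{th:main}.\qed

\section{Proof of Corollaries \ref{co:conc} and \ref{co:lsi}}
\label{se:proof:co}

The arguments are classical, and we give them to check that only symmetric
measures are involved. The duality is that of \cite{BobkovGotze}. The
log-Sobolev inequality for semiconvex functions follows \cite{GRS}.

\begin{proof}[Proof of Corollary \ref{co:conc}]
  Suppose that $g\in L^1(\mu)$ satisfies $f(x)\leq g(y)+n|x-y|^2$ for all
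  $x,y$. Let $f_k=\min(f,k)$, and let $\nu$ be the probability measure
  proportional to $\ee^{f_k}\mu$. It is symmetric and has finite entropy.
  Integrating against an optimal coupling of $\nu$ and $\mu$, and using
  \eqref{eq:T2}, we get
  \[
    \log\int\ee^{f_k}\dd\mu=\int f_k\,\dd\nu-H(\nu\mid\mu)
    \leq\int g\,\dd\mu+nW_2(\nu,\mu)^2-H(\nu\mid\mu)\leq\int g\,\dd\mu.
  \]
  By monotone convergence, $\log\int\ee^f\dd\mu\leq\int g\,\dd\mu$.

  For (1), we take $g=f+L^2/(4n)$. The tail bound follows from the Markov
  inequality applied to $\ee^{t\widetilde f}$ with $t=2nr/L^2$. For (2), we
  may assume that $|\nabla f|\in L^2(\mu)$. Concavity gives
  \[
    f(x)\leq f(y)+\nabla f(y)\cdot(x-y)+K|x-y|^2
    \leq f(y)+\frac{|\nabla f(y)|^2}{4(n-K)}+n|x-y|^2,
  \]
  so we take $g=f+|\nabla f|^2/(4(n-K))$. For (3), we apply (2) to
  $\varepsilon f$, with $K=O(\varepsilon)$. The left-hand side is
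  $\frac12\varepsilon^2\Var_\mu(f)+O(\varepsilon^3)$, and we divide by
  $\varepsilon^2$ and let $\varepsilon\to0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{co:lsi}]
  For (1), we may assume that $\nu=u\mu$ is a probability measure and that
  $A^2=\int|\nabla u|^2/u\,\dd\mu$ is finite. Set $\varphi=\log u$ and
  $H=H(\nu\mid\mu)<\infty$. Semiconvexity gives
  \[
    \varphi(x)-\varphi(y)\leq\nabla\varphi(x)\cdot(x-y)+K|x-y|^2.
  \]
  The function $\varphi$ lies between a quadratic polynomial and $u$, so it
  belongs to $L^1(\mu)$, and $\int\varphi\,\dd\mu\leq0$ by the Jensen
  inequality. Integrating against an optimal coupling of $\nu$ and $\mu$, and
  using \eqref{eq:T2}, we get
  \[
    H\leq A\,W_2(\nu,\mu)+KW_2(\nu,\mu)^2\leq A\sqrt{H/n}+KH/n.
  \]
  Hence $H\leq nA^2/(n-K)^2$.

  For (2), fix $\varepsilon>0$, and set $g=f^2+\varepsilon$ and
  $u(x)=\int g\,\dd\gamma^x$, where $\gamma^x$ is the law of $x+\sqrt t\,\xi$.
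  Then
  \[
    \Ent_{\mu^t}(g)=\int\Ent_{\gamma^x}(g)\,\dd\mu(x)+\Ent_\mu(u).
  \]
  Since $|\nabla\sqrt g|\leq|\nabla f|$, the Gaussian log-Sobolev inequality
  of \cite{Gross} bounds the first term by
  $\frac tn\int|\nabla f|^2\,\dd\mu^t$. The function $u$ is smooth, symmetric,
  and bounded above and below by positive constants. Moreover
  $\log u+\frac nt|\cdot|^2$ is the logarithm of a Laplace transform, hence
  convex. By the Cauchy--Schwarz inequality,
  $|\nabla u(x)|^2\leq4u(x)\int|\nabla f|^2\,\dd\gamma^x$. Property (1) with
  $K=n/t$ now gives
  \[
    \Ent_\mu(u)\leq\frac{4t^2}{n(t-1)^2}\int|\nabla f|^2\,\dd\mu^t,
  \]
  and it remains to let $\varepsilon\to0$.
\end{proof}

\section{Proof of Theorem \ref{th:circ}}
\label{se:proof:circ}

The transport inequality is a limit of Theorem \ref{th:main}. For the other
two inequalities we go back to Lemma \ref{le:tilt}, with a single copy of the
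gas and $n\to\infty$. The additional ingredient is the subharmonicity of
$\log|\cdot|$. It lowers the bound on the complex Hessian of $\cF_\tau$ from
the general value $1/\tau$ to $1/(1+\tau)$.

\begin{proof}
\noindent\emph{Step 1: reduction to bounded densities.}
Let $\eta^\varepsilon$ be the convolution of $\eta$ with the uniform law on
the centered disc of radius $\varepsilon$. It has a bounded density, its
second moment exceeds that of $\eta$ by $\varepsilon^2/2$, and
$W_2(\eta^\varepsilon,\eta)\leq\varepsilon$. The subharmonicity of
$\log|\cdot|$ gives $\cI(\eta^\varepsilon)\leq\cI(\eta)$, so that
$\cF(\eta^\varepsilon)\leq\cF(\eta)+\varepsilon^2/2$. The left-hand sides of
\eqref{eq:circ:T2} and \eqref{eq:circ:MY} are continuous for $W_2$, see Step 3
for the second one. We may thus assume that $\eta$ has a bounded density $p$.

In this case $\cI(\eta)$ and $\int p\log p$ are finite, and
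\[
  H(\eta^{\otimes n}\mid\mu_n)
  =n\int p\log p\,\dd z+n^2\int|z|^2\,\dd\eta+n(n-1)\cI(\eta)+\log c_{n,2}.
\]
By \eqref{eq:cn} and the Stirling formula,
$\log c_{n,2}=-\frac34n^2+O(n\log n)$. Hence
\begin{equation}\label{eq:Hlimit}
  \lim_{n\to\infty}n^{-2}H(\eta^{\otimes n}\mid\mu_n)=\cF(\eta).
\end{equation}

\medskip
\noindent\emph{Step 2: the transport inequality.}
Let $(X,Z)$ be an optimal coupling of $\eta^{\otimes n}$ and $\mu_n$. Since
$W_2(\eta_x,\eta_z)^2\leq|x-z|^2/n$, the inequality \eqref{eq:T2} gives
\[
  \EE W_2(\eta_X,\eta_Z)^2\leq n^{-2}H(\eta^{\otimes n}\mid\mu_n).
\]
By Lemma \ref{le:emp} and the triangle inequality, the left-hand side tends to
$W_2(\eta,\mu_\circ)^2$. With \eqref{eq:Hlimit}, this proves
\eqref{eq:circ:T2}. In particular, $\cF\geq0$ on $\mathcal{P}_2(\CC)$.

\medskip
\noindent\emph{Step 3: complex Hessian of the envelope.}
Fix $\tau>0$ and set $G(z)=n^2\cF_\tau(\eta_z)$ for $z\in\CC^n$. We check the
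assumptions of Lemma \ref{le:tilt} with
\[
  m=1,\qquad b=\frac n{1+\tau},\qquad c=\frac n\tau.
\]
The function $G$ is nonnegative. It is invariant because $\cF$ and $W_2$ are
invariant under rotations. The function $\sqrt{\cF_\tau}$ is the infimum, over
$\sigma$ with $\cF(\sigma)<\infty$, of the functions
$(\cF(\sigma)+W_2(\cdot,\sigma)^2/\tau)^{1/2}$. It is therefore
$\tau^{-1/2}$-Lipschitz for $W_2$, and $\sqrt G$ is
$\sqrt{n/\tau}$-Lipschitz.

Every coupling of $\eta_z$ with some $\sigma\in\mathcal{P}_2(\CC)$ can be
written as $\frac1n\sum_j\delta_{z_j}\otimes\sigma_j$ with
$\sigma_j\in\mathcal{P}_2(\CC)$, and then $\sigma=\frac1n\sum_j\sigma_j$. We
parametrize $\sigma_j$ as the law of $z_j/(1+\tau)+Y_j$, where
$Y=(Y_1,\ldots,Y_n)$ ranges over all square integrable random vectors of
$\CC^n$. With this choice the cross terms cancel:
\[
  \Bigl|\frac{z_j}{1+\tau}+Y_j\Bigr|^2
  +\frac1\tau\Bigl|\frac{\tau z_j}{1+\tau}-Y_j\Bigr|^2
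  =\frac{|z_j|^2}{1+\tau}+\frac{1+\tau}{\tau}|Y_j|^2.
\]
Denoting by $Y'$ an independent copy of $Y$, we obtain
\[
  \frac{n|z|^2}{1+\tau}-G(z)
  =\sup_Y\Bigl\{\sum_{j,k=1}^n\EE\log\Bigl|\frac{z_j-z_k}{1+\tau}+Y_j-Y'_k\Bigr|
  -n\frac{1+\tau}{\tau}\EE|Y|^2+\frac34n^2\Bigr\}.
\]
For fixed $Y$, the expression in braces is a function of $z$ with values in
$[-\infty,\infty)$. It satisfies the sub-mean value inequality on complex
lines, by the Fubini theorem, which applies since the positive parts of the
logarithms are integrable. The left-hand side is continuous, so it is
plurisubharmonic.

\medskip
\noindent\emph{Step 4: the Moreau--Yosida inequality.}
We apply Lemma \ref{le:tilt} with $\mu=\mu_n$, $\kappa=n$, and
$\nu=\eta^{\otimes n}$. For $0<s<1+\tau$, and with $X,Z$ as in Step 2, it
reads
\[
  \EE\cF_\tau(\eta_X)\leq\frac{H(\eta^{\otimes n}\mid\mu_n)}{sn^2}
  +\Bigl(1-\frac s{1+\tau}\Bigr)^{-(1+\tau)/\tau}\EE\cF_\tau(\eta_Z).
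\]
The factor in the last term does not depend on $n$. By Lemma \ref{le:emp} and
the Lipschitz property of $\sqrt{\cF_\tau}$, we have
$\EE\cF_\tau(\eta_X)\to\cF_\tau(\eta)$ and
$\EE\cF_\tau(\eta_Z)\to\cF_\tau(\mu_\circ)=0$. Together with
\eqref{eq:Hlimit}, this gives $s\cF_\tau(\eta)\leq\cF(\eta)$. Letting
$s\uparrow1+\tau$ proves \eqref{eq:circ:MY}.

\medskip
\noindent\emph{Step 5: the log-Sobolev inequality.}
Since $\eta\in\mathcal{P}_2(\CC)$ has a bounded density, its potential
$U(z)=-\int\log|z-w|\,\dd\eta(w)$ is $\mathcal{C}^1$, with
\[
  \nabla U(z)=-\int\frac{z-w}{|z-w|^2}\,\dd\eta(w)
  \quad\text{and}\quad
  M=\sup|\nabla U|\leq1+2\pi\|p\|_\infty.
\]
Let $\sigma\in\mathcal{P}_2(\CC)$ with $\cI(\sigma)<\infty$. Then $\log|z-w|$
is integrable for $(\sigma+\eta)^{\otimes2}$. We have
$-\log|z|=\frac12\int_0^\infty(\ee^{-t|z|^2}-\ee^{-t})\,\dd t/t$, Gaussian
kernels are positive definite, and $\sigma-\eta$ has zero mass. This gives the
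classical inequality
\[
  \cI(\sigma)-2\int U\,\dd\sigma+\cI(\eta)\geq0.
\]
With $\Psi=|\cdot|^2+2U$, it reads
$\cF(\sigma)\geq\cF(\eta)+\int\Psi\,\dd(\sigma-\eta)$. Using an optimal
coupling of $\eta$ and $\sigma$, and writing the displacement as $\tau v$, we
deduce that
\[
  \cF_\tau(\eta)\geq\cF(\eta)-\tau\int S_\tau\,\dd\eta,
  \quad\text{where}\quad
  S_\tau(z)=\sup_{v\in\CC}\Bigl\{\frac{\Psi(z)-\Psi(z+\tau v)}\tau-|v|^2\Bigr\}.
\]
Combined with \eqref{eq:circ:MY}, this gives
\[
  \frac{\cF(\eta)}{1+\tau}\leq\int S_\tau\,\dd\eta.
\]
Now $\Psi(z)-\Psi(z+\tau v)\leq2\tau(|z|+M)|v|$. Hence
$0\leq S_\tau(z)\leq(|z|+M)^2$, and the supremum may be restricted to
$|v|\leq2(|z|+M)$. Since $\Psi$ is differentiable,
$S_\tau(z)\to\frac14|\nabla\Psi(z)|^2=|z+\nabla U(z)|^2$ as $\tau\to0$.
Dominated convergence yields \eqref{eq:circ:LSI}.

\medskip
\noindent\emph{Step 6: sharpness.}
Let $\eta$ be the translate of $\mu_\circ$ by $a\in\CC$. Then
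$\cF(\eta)=W_2(\eta,\mu_\circ)^2=|a|^2$. By the Newton theorem,
$-\nabla U(z)=z-a$ on the support of $\eta$, so the right-hand side of
\eqref{eq:circ:LSI} also equals $|a|^2$. Finally, \eqref{eq:circ:T2} and the
triangle inequality give
$\cF_\tau(\eta)\geq\min_{r\geq0}\{r^2+(|a|-r)^2/\tau\}=|a|^2/(1+\tau)$, so
\eqref{eq:circ:MY} is an equality too.
\end{proof}

\appendix
\section{Approximation lemmas}\label{se:app}

\begin{lemma}[Convergence of empirical measures]\label{le:emp}
  The following properties hold.
  \begin{enumerate}
  \item If $X^1,X^2,\ldots$ are independent random vectors of a Euclidean
    space, with common law $\nu$ having a finite second moment, then
    $\EE W_2(\frac1N\sum_{i=1}^N\delta_{X^i},\nu)^2\to0$ as $N\to\infty$.
  \item If $Z\sim\mu_n$, then $\EE W_2(\eta_Z,\mu_\circ)^2\to0$ as
    $n\to\infty$.
  \end{enumerate}
\end{lemma}

\begin{proof}
  Convergence for $W_2$ is equivalent to weak convergence together with
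  convergence of the second moment, see \citet[Th.~6.9]{Villani}. In (1), both
  hold almost surely by the law of large numbers. The squared distance is at
  most $\frac2N\sum_i|X^i|^2+2\EE|X^1|^2$, which is uniformly integrable, and
  (1) follows.

  For (2), the circular law states that $\eta_Z\to\mu_\circ$ weakly in
  probability, see for instance \cite{CHM}. Let $T$ be the nearest point
  projection onto the closed unit disc, and let $\eta'$ be the image of
  $\eta_Z$ by $T$. By bounded convergence, $\EE W_2(\eta',\mu_\circ)^2\to0$
  and $\EE\int|w|^2\,\dd\eta'\to1/2$. We have $|w-Tw|^2\leq|w|^2-|Tw|^2$ and
  $\EE|Z|^2=(n+1)/2$, hence
  \[
    \EE W_2(\eta_Z,\eta')^2\leq\frac{n+1}{2n}-\EE\int|w|^2\,\dd\eta'\longrightarrow0.
    \qedhere
  \]
\end{proof}

\begin{proof}[Reduction of Lemma \ref{le:hormander} to smooth weights]
  Let $\chi_\varepsilon$ be a standard radial mollifier, and set
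  $w_\varepsilon=a|\cdot|^2+(w-a|\cdot|^2)*\chi_\varepsilon$. These functions
  are smooth, have complex Hessian at least $a$ times the identity, and
  decrease to $w$ as $\varepsilon\downarrow0$. Set
  $A=\frac1a\int|\alpha|^2\ee^{-w}\dd z$. The estimate for smooth weights
  gives $u_\varepsilon$ with $\bar\partial u_\varepsilon=\alpha$ and
  \[
    \int|u_\varepsilon|^2\ee^{-w_\delta}\dd z
    \leq\int|u_\varepsilon|^2\ee^{-w_\varepsilon}\dd z\leq A
    \quad\text{for }\varepsilon\leq\delta.
  \]
  Along a sequence $\varepsilon\to0$, the functions $u_\varepsilon$ converge
  weakly in $L^2_{\mathrm{loc}}$ to some $u$. Then $\bar\partial u=\alpha$,
  and $\int|u|^2\ee^{-w_\delta}\dd z\leq A$ for all $\delta$ by weak lower
  semicontinuity. We conclude by monotone convergence as $\delta\downarrow0$.
\end{proof}

{\footnotesize
\begin{thebibliography}{99}

\bibitem[Berman(2019)]{Berman}
R.~J. Berman. Sharp deviation inequalities for the 2D Coulomb gas and quantum
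Hall states, I. arXiv:1906.08529, 2019.

\bibitem[Berndtsson(1998)]{Berndtsson}
B.~Berndtsson. Prekopa's theorem and Kiselman's minimum principle for
plurisubharmonic functions. \emph{Math. Ann.}, 312:785--792, 1998.

\bibitem[Biane(2003)]{Biane}
P.~Biane. Logarithmic Sobolev inequalities, matrix models and free entropy.
\emph{Acta Math. Sin. (Engl. Ser.)}, 19:497--506, 2003.

\bibitem[Biane and Voiculescu(2001)]{BianeVoiculescu}
P.~Biane and D.~Voiculescu. A free probability analogue of the Wasserstein
metric on the trace-state space. \emph{Geom. Funct. Anal.}, 11:1125--1138,
2001.

\bibitem[Bobkov and Götze(1999)]{BobkovGotze}
S.~G. Bobkov and F.~Götze. Exponential integrability and transportation cost
related to logarithmic Sobolev inequalities. \emph{J. Funct. Anal.},
163:1--28, 1999.

\bibitem[Boursier and Leblé(2026)]{BoursierLeble}
J.~Boursier and T.~Leblé. Existence of a fluid phase for the two-dimensional
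one-component plasma. arXiv:2611.17174, 2026.

\bibitem[Boutiah et~al.(2026)]{BKM}
S.~E. Boutiah, D.~Kinzebulatov, and K.~R. Madou. Uniform many-particle
spectral gap inequality and heat kernel bounds for strong attractive
interactions. arXiv:2609.17333, 2026.

\bibitem[Chafaï(2026)]{Chafai}
D.~Chafaï. An optimal Poincaré inequality for the complex Ginibre log-gas.
arXiv:2608.19358, 2026.

\bibitem[Chafaï et~al.(2018)]{CHM}
D.~Chafaï, A.~Hardy, and M.~Maïda. Concentration for Coulomb gases and Coulomb
transport inequalities. \emph{J. Funct. Anal.}, 275:1447--1483, 2018.

\bibitem[Chafaï and Lehec(2020)]{ChafaiLehec}
D.~Chafaï and J.~Lehec. On Poincaré and logarithmic Sobolev inequalities for a
class of singular Gibbs measures. In \emph{Geometric Aspects of Functional
Analysis}, Lecture Notes in Math. 2256. Springer, 2020.

\bibitem[Cordero-Erausquin(2002)]{Cordero02}
D.~Cordero-Erausquin. Santaló's inequality on $\mathbb{C}^n$ by complex
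interpolation. \emph{C. R. Math. Acad. Sci. Paris}, 334:767--772, 2002.

\bibitem[Cordero-Erausquin(2005)]{Cordero05}
D.~Cordero-Erausquin. On Berndtsson's generalization of Prékopa's theorem.
\emph{Math. Z.}, 249:401--410, 2005.

\bibitem[Fathi(2018)]{Fathi}
M.~Fathi. A sharp symmetrized form of Talagrand's transport-entropy inequality
for the Gaussian measure. \emph{Electron. Commun. Probab.}, 23, 2018.

\bibitem[Ginibre(1965)]{Ginibre}
J.~Ginibre. Statistical ensembles of complex, quaternion, and real matrices.
\emph{J. Math. Phys.}, 6:440--449, 1965.

\bibitem[Gozlan(2009)]{Gozlan}
N.~Gozlan. A characterization of dimension free concentration in terms of
transportation inequalities. \emph{Ann. Probab.}, 37:2480--2498, 2009.

\bibitem[Gozlan et~al.(2011)]{GRS}
N.~Gozlan, C.~Roberto, and P.-M. Samson. A new characterization of Talagrand's
transport-entropy inequalities and applications. \emph{Ann. Probab.},
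39:857--880, 2011.

\bibitem[Gross(1975)]{Gross}
L.~Gross. Logarithmic Sobolev inequalities. \emph{Amer. J. Math.},
97:1061--1083, 1975.

\bibitem[Guillin et~al.(2026)]{GLNW}
A.~Guillin, W.~Liu, B.~Nectoux, and L.~Wu. From one particle to $N$ particles:
uniform transport-information and log-Sobolev inequalities for Coulomb gases
on the torus. arXiv:2610.35350, 2026.

\bibitem[Hiai et~al.(2004)]{HPU}
F.~Hiai, D.~Petz, and Y.~Ueda. Free transportation cost inequalities via
random matrix approximation. \emph{Probab. Theory Related Fields},
130:199--221, 2004.

\bibitem[Hörmander(1965)]{Hormander}
L.~Hörmander. $L^2$ estimates and existence theorems for the $\bar\partial$
operator. \emph{Acta Math.}, 113:89--152, 1965.

\bibitem[Otto and Villani(2000)]{OttoVillani}
F.~Otto and C.~Villani. Generalization of an inequality by Talagrand and links
with the logarithmic Sobolev inequality. \emph{J. Funct. Anal.},
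173:361--400, 2000.

\bibitem[Rosenzweig(2026)]{Rosenzweig}
M.~Rosenzweig. Uniform logarithmic Sobolev inequalities for the 2D Coulomb gas
at the diffusive temperature scale. arXiv:2608.24863, 2026.

\bibitem[Suzuki(2026)]{Suzuki}
K.~Suzuki. Spectral gap for unlabelled Ginibre interacting Brownian motion.
arXiv:2608.17437, 2026.

\bibitem[Talagrand(1996)]{Talagrand}
M.~Talagrand. Transportation cost for Gaussian and other product measures.
\emph{Geom. Funct. Anal.}, 6:587--600, 1996.

\bibitem[Villani(2009)]{Villani}
C.~Villani. \emph{Optimal Transport: Old and New}. Springer, 2009.

\end{thebibliography}}
\end{document}
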